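\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\pmp}{p{$.$}m{$.$}p{$.$}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\um}{\overline{\mu}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sA}{\mathsf{A}}

\begin{document}

\title{Weak containment and the Jewett--Krieger theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Jewett--Krieger theorem, unique ergodicity, minimal model, weak containment, joinings, non-amenable groups}
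\subjclass[2020]{37A15, 37B05, 37A05}

\begin{abstract}
We determine which ergodic actions of a countable group have a uniquely ergodic topological model. Such a model exists precisely when the action is, in an asymptotic sense, weakly contained in each of its almost invariant pieces, and for free actions the model can then be made minimal. We also prove a relative version in terms of weak containment of joinings. It follows that the Jewett--Krieger theorem holds for all Bernoulli shifts, for groups with property (T), and for generic actions of all other groups, but fails for non-abelian free groups.
\end{abstract}
\maketitle

\section{Introduction} \label{sec:intro}

We study topological models for probability-measure-preserving ({\pmp}) actions of a countably infinite group $G$. A \emph{model} for $G \acts (X, \mu)$ is a continuous action of $G$ on a compact metrizable space, together with an invariant measure making it isomorphic to $G \acts (X, \mu)$. The model is \emph{uniquely ergodic} if it has no other invariant probability measure, and \emph{strictly ergodic} if it is also minimal. Jewett \cite{J70} and Krieger \cite{Kr72} proved that every ergodic action of $\Z$ has a strictly ergodic model, and Hansel and Raoult gave another proof \cite{HR73}. Weiss obtained a relative version \cite{W85}, and the theorem was carried over to free actions of amenable groups in work of Weiss and Rosenthal \cite{W85,Ros}.

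For general countable groups, Weiss showed that free actions have minimal models \cite{W12}. As far as we know, it has remained open whether unique ergodicity can always be achieved as well. One special case is an easy consequence of older work. An action with spectral gap has only one invariant mean on $L^\infty$ \cite{Ro81,Sc81}, and the Hahn--Banach theorem then yields a uniquely ergodic, though not necessarily minimal, model. In this paper we settle the general problem by giving a necessary and sufficient condition.

The condition is a form of weak containment, and we need some notation to state it. A \emph{window} is a finite symmetric subset of $G$ containing $1_G$. For a window $F$ and a measurable map $\phi$ from $X$ to a finite set, put $\phi^F(x) = (\phi(g x))_{g \in F}$. We write $\dist_\mu(\phi^F)$ for the law of this map, and we compare laws in the $\ell^1$-norm. A set $B$ of positive measure is \emph{$(K, \delta)$-invariant} if $\sum_{s \in K} \mu(B \setminus s^{-1} B) \leq \delta \mu(B)$, and $\mu_B$ is the normalized restriction of $\mu$ to $B$. We call $G \acts (X, \mu)$ \emph{weakly homogeneous} if for all $\phi$, $F$, and $\epsilon > 0$ there are a window $K$ and $\delta > 0$ such that every $(K, \delta)$-invariant set $B$ admits a map $\psi$, with the same target as $\phi$, satisfying
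$$|\dist_{\mu_B}(\psi^F) - \dist_\mu(\phi^F)| < \epsilon.$$
This is the inequality in Kechris' definition of weak containment \cite{K12}, except that the containing action has been replaced by an almost invariant piece of $X$, possibly of very small measure.

\begin{thm} \label{intro:main}
Let $G$ be a countably infinite group and let $G \acts (X, \mu)$ be an ergodic {\pmp} action. The following are equivalent.
\begin{enumerate}
\item[\rm (i)] The action has a uniquely ergodic model.
\item[\rm (ii)] The action is weakly homogeneous.
\end{enumerate}
If the action is free, then they are also equivalent to the following.
\begin{enumerate}
\item[\rm (iii)] The action has a strictly ergodic model on the Cantor set.
\end{enumerate}
\end{thm}

The relative version uses weak containment of joinings, a notion introduced by Seward \cite{S16} to compare relative Rokhlin entropies. Let $G$ act continuously on a zero-dimensional compact metrizable space $Y$, and let $\pi : X \rightarrow Y$ be measurable and equivariant. A \emph{$\pi$-map} is the composition of $\pi$ with a continuous finite-valued map on $Y$. The action is \emph{weakly homogeneous over $\pi$} if for all $\phi$, $F$, $\epsilon$ and every $\pi$-map $\rho$, every sufficiently invariant set $B$ admits a map $\psi$ with
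\begin{equation} \label{eqn:wh}
|\dist_{\mu_B}((\rho, \psi)^F) - \dist_\mu((\rho, \phi)^F)| < \epsilon.
\end{equation}
As in Seward's definition, $\rho$ is held fixed and only $\phi$ is copied.

\begin{thm} \label{intro:rel}
Let $G \acts (X, \mu)$ be ergodic and let $\pi : X \rightarrow Y$ be as above. The action has a uniquely ergodic model in which $\pi$ is continuous if and only if it is weakly homogeneous over $\pi$.
\end{thm}

Our first application is that the Jewett--Krieger theorem does not extend to all groups.

\begin{thm} \label{intro:fail}
If $G$ has the free group $\F_2$ as a quotient, then $G$ has a free weakly mixing {\pmp} action with no uniquely ergodic model.
\end{thm}

On the other hand, the criterion is often easy to verify. Part (ii) below covers every free ergodic action of an amenable group, so our results contain the classical theorem.

\begin{thm} \label{intro:pos}
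A free ergodic action $G \acts (X, \mu)$ has a strictly ergodic model in each of the following cases.
\begin{enumerate}
\item[\rm (i)] It has spectral gap. This is automatic when $G$ has property (T).
\item[\rm (ii)] It is weakly contained in a Bernoulli shift.
\item[\rm (iii)] The diagonal self-joining weakly contains the product self-joining as joinings with $G \acts (X, \mu)$. This holds for all countably infinite powers of actions.
\end{enumerate}
\end{thm}

In particular, the infinite power of the action in Theorem \ref{intro:fail} has a strictly ergodic model. So the existence of such a model does not pass to free factors. We record two further consequences.

\begin{cor} \label{intro:generic}
If $G$ does not have property (T), then a generic {\pmp} action of $G$ has a strictly ergodic model.
\end{cor}

\begin{cor} \label{intro:bern}
Let $G \acts (X, \mu)$ be free and ergodic, and let $G \acts (L^G, \lambda^G)$ be a non-trivial Bernoulli shift. Then $G \acts (X \times L^G, \mu \times \lambda^G)$ has a strictly ergodic model if and only if $G \acts (X, \mu)$ does.
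\end{cor}

Our method has a parallel in \cite{S16}. There an entropy bound is witnessed by finitely many partitions, the witnesses are copied across a weak containment of joinings, and the copying errors are paid for by sub-additivity. Here the bounds concern averages over almost invariant sets, and the witnesses are bounded flows. We copy the flows onto the almost invariant sets where the averages are wrong. The main difficulty is that infinitely many bounds must survive infinitely many rounds of copying, with no Rokhlin towers available to organize the repairs. This is handled in Sections \ref{sec:cut} and \ref{sec:unif}.

We remark that our models are not claimed to be finite-alphabet subshifts or to be free at every point. We also do not classify the groups for which every free ergodic action is weakly homogeneous.

\section{Preliminaries} \label{sec:pre}

Probability spaces are standard, all sets and maps are measurable, and null sets are ignored. Fix a {\pmp} action $G \acts (X, \mu)$. For a window $K$ and $A, B \subseteq X$ set
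$$e_K(A, B) = \sum_{s \in K} \mu(A \cap s^{-1} B), \qquad b_K(B) = e_K(B, X \setminus B), \qquad \partial_K A = \{x \in A : K x \not\subseteq A\}.$$
Since $K$ is symmetric, $e_K(A, B) = e_K(B, A)$. The following are immediate:
\begin{align}
b_K(A \cup B) - b_K(A) & = e_K(B, X \setminus (A \cup B)) - e_K(B, A) \quad \text{if } A \cap B = \varnothing, \label{eqn:union}\\
b_K(B \setminus E) & \leq b_K(B) + |K| \, \mu(B \cap E), \label{eqn:remove}\\
\mu(B \cap K E) & \leq b_K(B) + |K| \, \mu(B \cap E). \label{eqn:nbhd}
\end{align}

The \emph{upper mean} of $f \in L^\infty(X, \mu)$ is
$$\um(f) = \inf_{K, \delta} \ \sup \Big\{ \int f \ d \mu_B : B \text{ is } (K, \delta)\text{-invariant} \Big\},$$
and we write $\um(E)$ for $\um(\one_E)$. The upper mean is monotone and sublinear, it satisfies $\um(f) \geq \int f \, d\mu$, and it is unchanged when $f$ is replaced by a convex combination of its translates. Consider the inequality
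\begin{equation} \label{eqn:iso}
\int_B f \ d \mu \leq a \, \mu(B) + C \, b_K(B) \qquad \text{for all } B \subseteq X.
\end{equation}
It implies $\um(f) \leq a$. Conversely, if $\um(f) < a$ then (\ref{eqn:iso}) holds for some $K$ and $C$, because a set which is not $(K, \delta)$-invariant has $\mu(B) \leq b_K(B) / \delta$.

By an \emph{algebra} we mean a $G$-invariant Boolean subalgebra $\cA$ of the measure algebra of $X$. It is \emph{dense} if it is dense for the metric $\mu(A \triangle B)$. It is \emph{uniform} if $\um(E) = \mu(E)$ for all $E \in \cA$. It is \emph{syndetic} if $X$ is covered by finitely many translates of each non-null $E \in \cA$. The Stone space of a countable dense algebra is a zero-dimensional model with a measure of full support, and this model is minimal if the algebra is syndetic.

We write $\overline{\cA}$ for the algebra of all sets $E$ such that for every $\epsilon > 0$ there are $E' \subseteq E \subseteq E''$ with $E', E'' \in \cA$ and $\mu(E'' \setminus E') < \epsilon$. If $\cA$ is uniform, or syndetic, then so is $\overline{\cA}$.

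A \emph{flow} on a window $K$ is a family $w = (w_s)_{s \in K}$ of bounded non-negative functions on $X$. We set $\dv w(x) = \sum_{s \in K} (w_s(x) - w_s(s^{-1} x))$. The next lemma is a standard form of max-flow min-cut duality (compare \cite{L21}).

\begin{lem} \label{lem:flow}
Let $K$ be a window, let $f \in L^\infty(X, \mu)$, and let $c_s \geq 0$, $s \in K$, be bounded functions. For $B \subseteq X$ consider the inequality
\begin{equation} \label{eqn:cut}
\int_B f \ d \mu \leq \sum_{s \in K} \int_{B \setminus s^{-1} B} c_s \ d \mu.
\end{equation}
\begin{enumerate}
\item[\rm (1)] If a flow $w$ satisfies $w_s \leq c_s$ and $f \leq \dv w$ on $B$, then (\ref{eqn:cut}) holds.
\item[\rm (2)] If (\ref{eqn:cut}) holds for all $B \subseteq W$, then there is a flow $w$ with $w_s \leq c_s$ on $X$ and $f \leq \dv w$ on $W$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), note that $\int_B \dv w \, d\mu = \sum_s (\int_B w_s \, d\mu - \int_{s^{-1} B} w_s \, d\mu)$. For (2), consider the functions in $L^\infty(W)$ which lie below $\dv w$ for some flow $w \leq c$. They form a convex weak$^*$-closed set, being the sum of a compact convex set and a closed cone. If $f$ is not among them, then it is strictly separated from them by some $\beta \in L^1(W)$, and necessarily $\beta \geq 0$. Extending $\beta$ by $0$, we get
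$$\int \beta f \ d \mu > \sup_{w} \int \beta \, \dv w \ d \mu = \sum_{s \in K} \int c_s(x) \big( \beta(x) - \beta(s x) \big)_+ \ d \mu(x).$$
The opposite inequality follows by integrating (\ref{eqn:cut}) over the sets $\{\beta > r\}$, $r > 0$.
\end{proof}

\section{Weak homogeneity} \label{sec:wh}

In this section we check that weak homogeneity is necessary, and we prove the one lemma in which it is used to build models. Fix $\pi : X \rightarrow Y$ as in the introduction. The absolute case is the one where $Y$ is a point.

\begin{lem} \label{lem:nec}
If $G \acts (X, \mu)$ has a uniquely ergodic model in which $\pi$ is continuous, then it is weakly homogeneous over $\pi$.
\end{lem}

\begin{proof}
Identify $X$ with the model, and fix $\phi$, $\rho$, $F$, and $\epsilon$. Choose $\psi$ whose level sets have null boundary and with $\mu(\psi \neq \phi) < \epsilon / (4 |F|)$. Let $B_n$ be any sequence of sets with $b_K(B_n) / \mu(B_n) \rightarrow 0$ for all $K$. Every weak$^*$-limit point of $\mu_{B_n}$ is invariant, so $\mu_{B_n} \rightarrow \mu$. The level sets of $(\rho, \psi)^F$ have null boundary, so (\ref{eqn:wh}) holds for $B_n$ when $n$ is large. Hence it holds for all sufficiently invariant sets.
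\end{proof}

If $\rho$ is understood and $h$ is a function of $F$-patterns, we write $h[\psi]$ for the function $x \mapsto h((\rho, \psi)^F(x))$.

\begin{lem} \label{lem:copy}
Suppose that $G \acts (X, \mu)$ is weakly homogeneous over $\pi$. Let $\rho$ be a $\pi$-map, let $\phi : X \rightarrow \sA$ with $\sA$ finite, let $h \geq 0$ be a function of $F$-patterns, and let $0 < \eta < 1$. If $\int h[\phi] \, d \mu < \eta^2$, then there is $\psi : X \rightarrow \sA$ with $\mu(\psi \neq \phi) \leq \eta$ and $\um(h[\psi]) < 2 \eta$.
\end{lem}

\begin{proof}
The maps $X \rightarrow \sA$ form a complete metric space under $d(\psi, \psi') = \mu(\psi \neq \psi')$, and $\psi \mapsto \int h[\psi] \, d\mu$ is continuous and non-negative. Ekeland's variational principle \cite{E74} gives $\psi$ with $d(\psi, \phi) \leq \eta$ and
$$\int h[\psi] \ d \mu \leq \int h[\psi'] \ d \mu + \eta \, d(\psi, \psi') \qquad \text{for all } \psi'.$$
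If $B$ is sufficiently invariant, then weak homogeneity provides $\chi$ with $\int h[\chi] \, d \mu_B < \eta^2$. Let $\psi'$ equal $\chi$ on $B$ and $\psi$ elsewhere. Then $h[\psi'] = h[\chi]$ on $B \setminus \partial_F B$ and $h[\psi'] = h[\psi]$ off $F B$. The remaining points have measure at most $2 b_F(B)$. Therefore
$$\int_B h[\psi] \ d \mu \leq (\eta^2 + \eta) \mu(B) + 2 \|h\|_\infty b_F(B),$$
and so $\um(h[\psi]) \leq \eta^2 + \eta$.
\end{proof}

\section{Cuts and shields} \label{sec:cut}

Fix a window $K$ and write $e = e_K$ and $b = b_K$. In the next section a set $N$ of errors will be thinned out by erasing the errors inside a set $A$, at the price of new errors along $\partial_K A$. We first choose $A$ optimally.

\begin{lem} \label{lem:cut}
For every $N \subseteq X$ and $t > 0$ there is $A \subseteq X$ such that
\begin{enumerate}
\item[\rm (1)] $\mu(B \cap N) - t \mu(B) \geq e(B, X \setminus A) - e(B, A \setminus B)$ for all $B \subseteq A$;
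\item[\rm (2)] $N' = (N \setminus A) \cup \partial_K A$ satisfies $\mu(B \cap N') \leq t \mu(B) + b(B)$ for all $B \subseteq X$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $v(A) = \mu(A \cap N) - t \mu(A) - b(A)$. For $\beta : X \rightarrow [0, 1]$ we have
$$\int_0^1 v(\{\beta > r\}) \ d r = \int \beta (\one_N - t) \ d \mu - \sum_{s \in K} \int \big( \beta(x) - \beta(s x) \big)_+ \ d \mu(x).$$
The right-hand side is concave and $L^2$-continuous in $\beta$, so it attains its maximum by weak compactness. Hence some set $A$ maximizes $v$. Clause (1) is the inequality $v(A) \geq v(A \setminus B)$, rewritten by (\ref{eqn:union}). Similarly, $v(A) \geq v(A \cup B)$ gives
$$\mu((B \cap N) \setminus A) \leq t \mu(B) + e(B \setminus A, X \setminus (A \cup B)) - e(B \setminus A, A).$$
We also have
$$\mu(B \cap \partial_K A) \leq e(B \cap A, B \setminus A) + e(B \cap A, X \setminus (A \cup B)).$$
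Adding these two inequalities gives (2).
\end{proof}

We will apply Lemma \ref{lem:cut} infinitely many times, and we need to control the union $M$ of all the sets $A$ that it produces. The next definition gives an inequality which bounds $M$ and is preserved, with no loss in the constants, when $M$ grows.

\begin{defn} \label{defn:shield}
Let $t, m > 0$ and $\kappa \geq 0$, and let $M' \subseteq M \subseteq X$. The pair $(M, M')$ is a \emph{$(K, t, m, \kappa)$-shield for $N$} if every $B \subseteq X \setminus M'$ satisfies
\begin{multline} \label{eqn:shield}
\mu((B \cap N) \setminus M) - t \mu(B \setminus M) + m \mu(B \cap M) + e(B \cap M, X \setminus M)\\
\leq b(B) + e(B \cap M, M \setminus B) + \kappa \mu(B).
\end{multline}
\end{defn}

Inequality (\ref{eqn:shield}) is an instance of (\ref{eqn:cut}). Namely, take $c_s(x) = 1 + \one_M(x) \one_M(s x)$, take $f = \one_N - t - \kappa$ off $M$, and take $f(x) = m - \kappa + |\{s \in K : s x \notin M\}|$ on $M$.

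\begin{lem} \label{lem:shield}
Shields have the following properties.
\begin{enumerate}
\item[\rm (1)] For fixed $B$, inequality (\ref{eqn:shield}) depends only on $(B \cap N) \setminus M$ and $M \cap K B$, and it remains true if points outside $B$ are added to $M$. If it holds for disjoint sets $B_1$ and $B_2$ with $e(B_1, B_2) = 0$, then it holds for $B_1 \cup B_2$.
\item[\rm (2)] Let $(M, M')$ be a $(K, t, m, \kappa)$-shield for $N$, and let $A$ be given by Lemma \ref{lem:cut} for $N$ and some $t' \geq t + m$. Then $(M \cup A, M')$ is a $(K, t, m, \kappa)$-shield for every set which agrees with $N$ off $A$.
\item[\rm (3)] If $(M, M')$ is a $(K, t, m, \kappa)$-shield with $\kappa \leq m / 2$, then for all $B \subseteq X$
$$\mu(B \cap M) \leq (1 + 4 |K| / m) \big( \mu(B \cap M') + b(B) \big).$$
\end{enumerate}
\end{lem}

\begin{proof}
(1). Adding points outside $B$ to $M$ can only decrease the left-hand side and increase the right-hand side. The other claims are clear.

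(2). Fix $B \subseteq X \setminus M'$. Set $M^+ = M \cup A$, $B_0 = B \cap M$, and $B_1 = (B \cap A) \setminus M$. Lemma \ref{lem:cut}.(1), applied to $B_1 \subseteq A \subseteq M^+$, gives
$$\mu(B_1 \cap N) - t \mu(B_1) \geq m \mu(B_1) + e(B_1, X \setminus M^+) - e(B_1, B_0) - e(B_1, M^+ \setminus B).$$
Also $e(B_0, X \setminus M) \geq e(B_0, X \setminus M^+) + e(B_0, B_1)$. So replacing $M$ by $M^+$ raises the left-hand side of (\ref{eqn:shield}) by at most $e(B_1, M^+ \setminus B)$. It raises the right-hand side by at least this much. Finally, the inequality for $M^+$ does not involve $N \cap A$.

(3). Apply (\ref{eqn:shield}) to $B' = (B \cap M) \setminus M'$. Since $b(B') = e(B', X \setminus M) + e(B', M \setminus B')$, we obtain
$$\frac{m}{2} \mu(B') \leq 2 e(B', M \setminus B') \leq 2 b(B) + 2 |K| \, \mu(B \cap M').$$
Now use $\mu(B \cap M) = \mu(B') + \mu(B \cap M')$.
\end{proof}

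\section{Uniform algebras} \label{sec:unif}

In this section $G \acts (X, \mu)$ is ergodic and weakly homogeneous over $\pi$. We will construct a dense uniform algebra from a map $\psi : X \rightarrow \{0, 1\}^\N$, where $\N = \{1, 2, \ldots\}$.

The construction has one level for each $j \in \N$. At level $j$ we use Lemma \ref{lem:copy} to give a set $D_j(\psi)$ of bad points a small upper mean, and we store a copy of the result. Later levels damage this bound, and the damage is recorded in a set $N_j$. Where $N_j$ is too dense, we restore the stored copy. Shields ensure that restorations at lower levels do little harm at level $j$.

Set $\epsilon_j = 2^{-j}$. Fix increasing windows $G_j$ with union $G$. Fix $\pi$-maps $\rho_j$, each a function of the next, such that every $\pi$-map is a function of some $\rho_j$. Write $\psi_{\leq j}$ for the first $j$ coordinates of $\psi$. To level $j$ we will attach windows $F_j \subseteq K_j$ with $K_{j-1} \subseteq F_j$ (where $K_0 = \{1_G\}$), a set $\cD_j$ of $F_j$-patterns, and a constant $C_j > 0$. These determine $b_j = b_{K_j}$, the set
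$$D_j(\psi) = \{x \in X : (\rho_j, \psi_{\leq j})^{F_j}(x) \in \cD_j\},$$
and, recursively, the constants
\begin{gather*}
t_{i,j} = (1 - 2^{-j}) \tau_i, \qquad m_{i,j} = 2^{-j} \tau_i \qquad (i \leq j),\\
L_j = \prod_{i < j} \big( 2 + 4 |K_i| / m_{i,j} \big), \qquad \Lambda_j = |F_j| L_j,\\
\Gamma_j = 1 + \Lambda_j + C_j |K_j|, \qquad \tau_j = \epsilon_j / \Gamma_j.
\end{gather*}
Note that $t_{i,j} = t_{i,j-1} + m_{i,j}$ for $i < j$. Note also that $\Lambda_j$ depends only on $F_j$ and the earlier levels.

\begin{defn}
An \emph{$l$-state} consists of a map $\psi : X \rightarrow \{0, 1\}^\N$ and, for each $j \leq l$, sets $N_j, U_j, M_{1,j}, \ldots, M_{j,j}$, called the sets of level $j$. We require the following for each $j \leq l$.
\begin{enumerate}
\item[\rm (S1)] $N_j \subseteq M_{j,j} \subseteq M_{j-1,j} \subseteq \cdots \subseteq M_{1,j}$.
\item[\rm (S2)] $D_j(\psi) \subseteq U_j \cup F_j M_{1,j}$.
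\item[\rm (S3)] There is $\kappa < 3 \epsilon_j$ such that all $B \subseteq X \setminus N_j$ satisfy
$$\mu(B \cap U_j) + \Lambda_j \mu(B \cap M_{j,j}) \leq \kappa \mu(B) + C_j b_j(B).$$
\item[\rm (S4)] For each $i < j$ there is $\kappa < m_{i,j} / 2$ such that $(M_{i,j}, M_{i+1,j})$ is a $(K_i, t_{i,j-1}, m_{i,j}, \kappa)$-shield for $N_i$.
\end{enumerate}
The $l$-state is \emph{reduced} if for all $i \leq l$
\begin{equation} \label{eqn:reduced}
\mu(B \cap N_i) \leq t_{i,l} \, \mu(B) + b_i(B) \qquad \text{for all } B \subseteq X.
\end{equation}
To \emph{mark} a set $Z$ at level $j$ is to add $Z$ to each of $N_j, M_{1,j}, \ldots, M_{j,j}$.
\end{defn}

The point of the next estimate is that its constants do not depend on $l$.

\begin{lem} \label{lem:est}
In every $l$-state, for all $j \leq l$ and $B \subseteq X$,
\begin{equation} \label{eqn:chain}
\mu(B \cap M_{1,j}) \leq L_j \big( \mu(B \cap M_{j,j}) + b_j(B) \big).
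\end{equation}
If the state is reduced, then moreover
\begin{equation} \label{eqn:bad}
\mu(B \cap D_j(\psi)) \leq 4 \epsilon_j \mu(B) + (1 + \Lambda_j + C_j + \Gamma_j) b_j(B).
\end{equation}
\end{lem}

\begin{proof}
Inequality (\ref{eqn:chain}) follows by iterating Lemma \ref{lem:shield}.(3), since $b_i \leq b_j$ for $i < j$. From (S2), (\ref{eqn:nbhd}), and (\ref{eqn:chain}) we get
$$\mu(B \cap D_j(\psi)) \leq \mu(B \cap U_j) + \Lambda_j \mu(B \cap M_{j,j}) + (1 + \Lambda_j) b_j(B).$$
Applying (S3) to $B \setminus N_j$ and using (\ref{eqn:remove}) gives
$$\mu(B \cap U_j) + \Lambda_j \mu(B \cap M_{j,j}) \leq 3 \epsilon_j \mu(B) + C_j b_j(B) + \Gamma_j \mu(B \cap N_j).$$
Finally, $\Gamma_j \mu(B \cap N_j) \leq \epsilon_j \mu(B) + \Gamma_j b_j(B)$ by (\ref{eqn:reduced}).
\end{proof}

We next describe the restoration. Let $\Phi$ be an $l$-state, let $i < l$, and let $\Phi_i$ be an $i$-state whose set $N_i$ is empty. Apply Lemma \ref{lem:cut} to the set $N_i$ of $\Phi$, with window $K_i$ and $t = t_{i,l}$, to obtain $A$. Write $\partial A = \partial_{K_i} A$. The \emph{repair of $\Phi$ at level $i$ from $\Phi_i$} consists of three changes.
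\begin{enumerate}
\item[\rm (a)] Inside $A$, replace $\psi$ and all sets of levels $j \leq i$ by those of $\Phi_i$.
\item[\rm (b)] Mark $\partial A$ at all levels $j \leq i$.
\item[\rm (c)] Add $A$ to $M_{k,j}$ whenever $k \leq i < j \leq l$.
\end{enumerate}

\begin{lem} \label{lem:repair}
The repair of $\Phi$ at level $i$ is an $l$-state. It satisfies (\ref{eqn:reduced}) for the index $i$, and it has the same sets $N_j$ as $\Phi$ for $j > i$.
\end{lem}

\begin{proof}
The new set $N_i$ is $(N_i \setminus A) \cup \partial A$, so (\ref{eqn:reduced}) for $i$ is Lemma \ref{lem:cut}.(2). The last claim and (S1) are clear. We check (S2)--(S4). All sets below are those of the repaired state.

First let $j \leq i$. If $x \notin F_j M_{1,j}$ then $F_j x$ misses $\partial A$. Since $F_j \subseteq K_i$, it follows that $F_j x$ lies entirely inside $A$ or entirely outside $A$. So (S2) at $x$ is inherited from $\Phi_i$ or from $\Phi$. A test set $B$ for (S3) or (S4) misses $\partial A$. Hence $B_1 = B \cap A$ and $B_2 = B \setminus A$ satisfy
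$$e_{K_i}(B_1, B_2) = 0, \qquad K_i B_1 \subseteq A, \qquad K_i B_2 \subseteq (X \setminus A) \cup \partial A.$$
Up to the marking of $\partial A$, which lies outside $B$, the sets $N_k$ and $M_{k,j}$ with $k \leq j$ agree with those of $\Phi_i$ on $K_i B_1$ and with those of $\Phi$ on $K_i B_2$. Likewise $U_j$ agrees with that of $\Phi_i$ on $B_1$ and with that of $\Phi$ on $B_2$. So (S3) holds for $B_1$ and for $B_2$, and it is additive over this splitting. The same is true of (S4) by Lemma \ref{lem:shield}.(1). In each case we use the larger of the two values of $\kappa$.

Now let $j > i$. The map $\psi$ has changed only on $A \subseteq M_{1,j}$, so (S2) persists. The sets occurring in (S3) have not changed. Consider (S4) for the pair $(M_{k,j}, M_{k+1,j})$. If $k > i$ then nothing has changed. If $k < i$ then all changes occur inside $A \subseteq M_{k+1,j}$, and Lemma \ref{lem:shield}.(1) applies. If $k = i$ then Lemma \ref{lem:shield}.(2) applies, because $t_{i,l} \geq t_{i,j} = t_{i,j-1} + m_{i,j}$.
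\end{proof}

We can now prove the main theorem of this section.

\begin{thm} \label{thm:unif}
Let $G \acts (X, \mu)$ be ergodic and weakly homogeneous over $\pi$. Then there is a countable dense uniform algebra which contains $\pi^{-1}(V)$ for every clopen $V \subseteq Y$.
\end{thm}

\begin{proof}
Fix sets $A_1, A_2, \ldots$ such that every tail of this sequence is dense in the measure algebra, and let $\psi^0 = (\one_{A_j})_{j \in \N}$. We view $\psi^0$ as a reduced $0$-state. At stage $l \geq 1$ we start from a reduced $(l-1)$-state with map $\psi^{l-1}$. We will choose the parameters of level $l$, an $l$-state $\Phi_l$ with $N_l = \varnothing$, and a reduced $l$-state whose map $\psi^l$ satisfies
\begin{equation} \label{eqn:move}
\mu(\psi^l \neq \psi^{l-1}) \leq 4 \epsilon_l.
\end{equation}
All maps appearing up to stage $l$ will agree with $\psi^0$ in the coordinates beyond $l$.

\emph{Step 1: the bad patterns.} Let $\cH_l$ be the finite family of all $\{0, 1\}$-valued functions of the possible patterns $(\rho_l, \psi_{\leq l})^{G_l}$. For $u \in \cH_l$ set $a_{u,l} = \int u[\psi^{l-1}] \, d \mu$. The closed convex hull in $L^2$ of the translates of the vector-valued function $(u[\psi^{l-1}])_{u \in \cH_l}$ has a unique element of least norm. This element is invariant, so by ergodicity it is the constant $(a_{u,l})_u$. Hence there is a finitely supported probability measure $p_l$ on $G$ such that, for $\psi = \psi^{l-1}$, the condition
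\begin{equation} \label{eqn:good}
\Big| \sum_{g \in G} p_l(g) \, u[\psi](g x) - a_{u,l} \Big| \leq \epsilon_l \qquad \text{for all } u \in \cH_l
\end{equation}
fails on a set of measure less than $\epsilon_l^2$. Choose a window $F_l$ containing $K_{l-1}$ and $G_l \cdot \operatorname{supp}(p_l)$. Let $\cD_l$ be the set of $F_l$-patterns for which (\ref{eqn:good}) fails. This determines $\Lambda_l$.

\emph{Step 2: copying the witnesses.} The current state satisfies finitely many families of inequalities: (S3) and (S4) at the levels below $l$, and (\ref{eqn:reduced}) for the indices below $l$. Each family has the form (\ref{eqn:cut}) for all subsets $B$ of some set $W$. In each case $f(x)$, $c_s(x)$, and $\one_W(x)$ are determined by the restriction of the state to $K_{l-1} x$. Choose a flow for each family by Lemma \ref{lem:flow}.(2), and round its values down to multiples of a small number. The rounded flows take finitely many values and satisfy $f - \sigma \leq \dv w$ on $W$, where $\sigma > 0$ is as small as we like. We require that $\sigma < m_{i,l} / 2$ for all $i < l$, and that every $\kappa$ in (S3) and (S4) still obeys its strict bound after $\sigma$ is added.

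Let $\phi$ be the finite-valued map which records $\psi^{l-1}_{\leq l}$, all sets of the current state, and all rounded flows. Call an $F_l$-pattern \emph{illegal} if $(\rho_l, \phi)^{F_l}$ takes that value with probability zero. Let $h$ be the indicator of the patterns that are bad in the sense of Step 1, plus $\Lambda_l$ times the indicator of the illegal patterns. Then $\int h[\phi] \, d \mu < \epsilon_l^2$. Lemma \ref{lem:copy} and (\ref{eqn:iso}) provide a map $\phi'$ with $\mu(\phi' \neq \phi) \leq \epsilon_l$, a window $K_l \supseteq F_l$, and $C_l > 0$ such that
\begin{equation} \label{eqn:new}
\int_B h[\phi'] \ d \mu \leq 2 \epsilon_l \mu(B) + C_l b_l(B) \qquad \text{for all } B \subseteq X.
\end{equation}
All parameters of level $l$ are now fixed.

Define $\Phi_l$ as follows. Read off $\psi_{\leq l}$ and the sets of levels below $l$ from $\phi'$, and keep the remaining coordinates of $\psi$. Let $Z$ be the set of $x$ for which $(\rho_l, \phi')^{F_l}(x)$ is illegal, and mark $Z$ at all levels below $l$. Set
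$$N_l = \varnothing, \qquad U_l = D_l(\psi), \qquad M_{1,l} = \cdots = M_{l,l} = Z.$$

We check that $\Phi_l$ is an $l$-state. Before the marking, every almost sure relation among the values of $(\rho_l, \phi)$ on $F_l x$ holds for $(\rho_l, \phi')$ at every $x \notin Z$. This gives (S1) and (S2) at the levels below $l$. It also shows that the copied flows satisfy their pointwise inequalities off $Z$. By Lemma \ref{lem:flow}.(1), each of our families of inequalities therefore holds for the copied sets, with an extra term $\sigma \mu(B)$, for all of its test sets $B$ which miss $Z$. Marking $Z$ does not harm these inequalities, by Lemma \ref{lem:shield}.(1), and afterwards all test sets for (S3) and (S4) miss $Z$. So (S3) and (S4) hold below level $l$.

At level $l$, conditions (S1) and (S2) are trivial, and (S3) is (\ref{eqn:new}). Condition (S4) asks for some $\kappa < m_{i,l} / 2$ such that
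$$\mu(B \cap N_i) \leq (t_{i,l-1} + \kappa) \mu(B) + b_i(B) \qquad \text{for all } B \subseteq X \setminus Z.$$
This is the copied form of (\ref{eqn:reduced}), with $\kappa = \sigma$.

\emph{Step 3: repairs.} Starting from $\Phi_l$, repair at level $i$ from $\Phi_i$ for $i = l-1, l-2, \ldots, 1$, in this order. By Lemma \ref{lem:repair} the result is a reduced $l$-state with $N_l = \varnothing$. Let $\psi^l$ be its map. By rule (c), the repairs change $\psi$ only inside the final set $M_{1,l}$. Taking $B = X$ in (\ref{eqn:chain}) and (S3) gives $\mu(M_{1,l}) \leq L_l \mu(M_{l,l}) \leq 3 \epsilon_l$. This proves (\ref{eqn:move}) and completes stage $l$.

\emph{Step 4: the limit.} By (\ref{eqn:move}) and the Borel--Cantelli lemma, $\psi^l(x)$ is eventually constant for almost every $x$. Call the limit $\psi$. Let $\cA$ be the algebra generated by the level sets of the $\pi$-maps and of the coordinates of $\psi$. The $l^\text{th}$ coordinate of $\psi$ differs from $\one_{A_l}$ on a set of measure at most $8 \epsilon_l$, so $\cA$ is dense.

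Inequality (\ref{eqn:bad}) holds for $\psi^l$ for all $l \geq j$, so it holds for $\psi$. Thus $\mu(D_j(\psi)) \leq \um(D_j(\psi)) \leq 4 \epsilon_j$. Given $E \in \cA$, for all large $j$ we have $\one_E = u[\psi]$ for some $u \in \cH_j$. Since (\ref{eqn:good}) holds off $D_j(\psi)$, we get $\um(E) \leq a_{u,j} + 5 \epsilon_j$ and $\mu(E) \geq a_{u,j} - 5 \epsilon_j$. Letting $j \rightarrow \infty$ shows that $\um(E) = \mu(E)$.
\end{proof}

\section{Syndetic algebras} \label{sec:min}

For a non-amenable group, a uniquely ergodic system with a measure of full support need not be minimal. In this section we arrange for minimality by planting patterns at widely separated places. This device is familiar from \cite{W12}, and we organize it by a gluing property in the manner of \cite{FT17,GTWZ}. What must be added is that the planting preserves uniformity.

The \emph{name} of $x$ under $\phi : X \rightarrow \sA$ is the element $g \mapsto \phi(g x)$ of $\sA^G$, and $G$ acts on $\sA^G$ by right translation. A subset $S$ of $G$ or of $X$ is \emph{$Q$-separated} if $s S \cap S = \varnothing$ for all $s \in Q \setminus \{1_G\}$. Such a set is \emph{maximal} if $Q S$ is everything. A subshift of finite type $\Sigma \subseteq \sA^G$ is \emph{flexible}, with window $R$, if for all $y, z \in \Sigma$ and finite $W \subseteq G$ some element of $\Sigma$ equals $y$ on $W$ and equals $z$ off $R W$. We call this pasting $y$ into $z$ on $W$.

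\begin{lem} \label{lem:flex}
Let $\Sigma$ be flexible with window $R$, let $p$ be a pattern on a window $P$ which occurs in $\Sigma$, and let $Q \supseteq P R P$ be a window. Let $\Sigma'$ be the set of pairs $(y, \one_S)$ such that $y \in \Sigma$, the set $S \subseteq G$ is maximal $Q$-separated, and $y(g c) = p(g)$ for all $g \in P$ and $c \in S$. Then $\Sigma'$ is a flexible subshift of finite type.
\end{lem}

\begin{proof}
It is clearly of finite type. Fix $(y, \one_S), (z, \one_T) \in \Sigma'$ and a finite set $W$. The set $(S \cap Q^3 W) \cup (T \setminus Q^6 W)$ is $Q$-separated. Extend it to a maximal $Q$-separated set $S'$. By maximality of $S$ and $T$, the added points lie in $Q^7 W \setminus Q^2 W$.

Paste $y$ into $z$ on $Q^4 W$. The result equals $z$ off $Q^5 W$, so it carries $p$ at all points of $S \cap Q^3 W$ and of $T \setminus Q^6 W$. Next paste $p$ on $P c$ for each of the finitely many added points $c$ in turn. Each such step changes only $R P c$, which misses $W$ and misses $P c'$ for all other $c' \in S'$. Together with $\one_{S'}$, the result is an element of $\Sigma'$ which equals $(y, \one_S)$ on $W$ and $(z, \one_T)$ off $Q^8 W$.
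\end{proof}

\begin{thm} \label{thm:min}
Let $G$ be non-amenable and let $G \acts (X, \mu)$ be free. If there is a countable dense uniform algebra, then there is one which is also syndetic.
\end{thm}

\begin{proof}
Let $\cA$ be the given algebra. We first note that $\overline{\cA}$ contains a maximal $Q$-separated set for every window $Q$. Indeed, $\cA$ separates the points of a conull set and the action is free, so $X$ can be partitioned into countably many $Q$-separated sets $W_n \in \cA$. Define $W_n' = W_n \setminus Q (W_1' \cup \cdots \cup W_{n-1}')$. Then $\bigcup_n W_n'$ is maximal $Q$-separated. It belongs to $\overline{\cA}$ because it meets each $W_n$ in a member of $\cA$.

List $\cA$ as $A_1, A_2, \ldots$ with each member repeated infinitely often, and let $G_n$ be increasing windows with union $G$. By Kesten's theorem \cite{Ke59}, for each $k \geq 1$ there is a symmetric probability measure $\nu_k$, supported on a window $T_k$, whose convolution operator on $\ell^2(G)$ has norm at most $1 / k$.

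We construct flexible subshifts $\Sigma_n$ over $\{0, 1\}^{2n}$ and $\overline{\cA}$-measurable maps $\phi_n$ whose names lie in $\Sigma_n$, starting from a one-point alphabet. At stage $n$ let $\Sigma = \Sigma_{n-1} \times \{0, 1\}^G$, which is flexible with some window $R$, and let $\phi = (\phi_{n-1}, \one_{A_n})$. By repeated pasting we find a pattern $p$ on a window $P$ which occurs in $\Sigma$ and contains a translate of every $G_n$-pattern of $\Sigma$. Set $V_n = R P$. Let $Q \supseteq P R P$ be a large window, and let $S_n \in \overline{\cA}$ be maximal $Q$-separated.

For each $x \in S_n$, change $\phi$ on $V_n x$ so that $p$ appears on $P x$ and the name stays in $\Sigma$. Use the first such change in a fixed ordering. Since $\Sigma$ is of finite type, this is a local rule, and the changes at distinct points of $S_n$ do not interact when $Q$ is large. Let $\phi_n$ consist of the changed map together with $\one_{S_n}$, and let $\Sigma_n$ be the subshift $\Sigma'$ of Lemma \ref{lem:flex}.

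We impose one more largeness condition on $Q$. For $1 \leq k \leq n$ set $Z_{k,n} = \bigcup_{k < i \leq n} V_i S_i$, and join two points of $Z_{k,n}$ if they differ by an element of $T_k^2$. We require that the components of these graphs be uniformly finite. Suppose inductively that a window $H$ contains $T_k^2$ for all $k < n$, and that each component of each $Z_{k,n-1}$ lies in $H x$ for each of its points $x$. If $Q \supseteq V_n^{-1} H^3 V_n$, then no component of $Z_{k,n}$ meets two of the sets $V_n x$ with $x \in S_n$. So the inductive hypothesis holds again, with a larger $H$.

Set $Z_k = \bigcup_n Z_{k,n}$. We claim that $\um(Z_k) \leq 1 / k$. Let $\Pi f(x) = \sum_s \nu_k(s) f(s x)$. A set $E \subseteq Z_{k,n}$ has finite components, each of which is a copy of a subset of $G$. Averaging over these components gives $\|\Pi \one_E\|_2^2 = \langle \Pi^2 \one_E, \one_E \rangle \leq \mu(E) / k^2$. By monotone convergence this holds for all $E \subseteq Z_k$. Taking $E = B \cap Z_k$ we obtain
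$$\mu(E) - b_{T_k}(B) \leq \langle \one_E, \Pi \one_B \rangle = \langle \Pi \one_E, \one_B \rangle \leq \mu(B) / k,$$
which proves the claim.

After stage $k$, the first $2k$ coordinates change only inside $Z_k$, and $\mu(Z_k) \rightarrow 0$. So each coordinate converges almost everywhere, and the names of the first $2k$ limit coordinates lie in $\Sigma_k$. Let $\cB$ be the algebra generated by the limit coordinates. It is dense because coordinate $2n - 1$ equals $\one_{A_n}$ off $Z_{n-1}$.

Suppose that $E \in \cB$ is determined by finitely many coordinates on a window $F$. For all large $k$, it agrees off $F Z_k$ with a member of $\overline{\cA}$. Hence $\um(E) \leq \mu(E) + 2 |F| / k$, and so $\cB$ is uniform. If $E$ is non-null then, for some $n$, it contains the set of occurrences of a $G_n$-pattern of $\Sigma_{n-1}$. This pattern appears in the pattern $p$ of stage $n$. So $E$ contains a translate of the set where the limit coordinate $2n$ equals $1$. That set is maximal $Q$-separated for the window $Q$ of stage $n$. Thus $\cB$ is syndetic.
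\end{proof}

\section{Uniquely ergodic models} \label{sec:model}

The Stone space of a uniform algebra need not be uniquely ergodic. For example, the clopen sets of a Bernoulli shift over a non-amenable group form a uniform algebra. To exclude the other invariant measures we add to the algebra the flows which witness its uniformity. The next lemma shows that this can be done without destroying uniformity.

\begin{lem} \label{lem:jordan}
Let $\cA$ be a dense uniform algebra, let $E \in \overline{\cA}$, and let $\epsilon > 0$. Then there is a finite-valued $\overline{\cA}$-measurable flow $w$ with $\one_E \leq \mu(E) + \epsilon + \dv w$.
\end{lem}

\begin{proof}
By enlarging $E$ slightly we may assume that $E \in \cA$. Set $f = \one_E - \mu(E)$. Call a function \emph{simple} if it is finite-valued and its level sets lie in $\cA$. Since $\um(f) = 0$, inequality (\ref{eqn:iso}) and Lemma \ref{lem:flow} give a window $K$, a constant $C$, and a flow $w^0$ with values in $[0, C]$ such that $f \leq \epsilon / 4 + \dv w^0$.

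We construct flows $w^n$ with values in $[0, C]$, numbers $\delta_n < \epsilon / 2$, and decreasing sets $E_n \in \cA$ with $\mu(E_n) \leq 2^{-n}$. They will satisfy $f \leq \delta_n + \dv w^n$, and off $E_n$ the flow $w^n$ will be simple and equal to $w^{n+1}$. Start with $\delta_0 = \epsilon / 4$ and $E_0 = X$.

Given stage $n$, choose an integer $r \geq 1$ so large that $\delta_{n+1} = \delta_n + (1 + C |K|) / r$ is less than $\epsilon / 2$. Choose a simple flow $v$ with values in $[0, C]$ which equals $w^n$ off $E_n$ and is close to $w^n$ in $L^1$. The set $V = \{f > \delta_n + 1 / r + \dv v\}$ belongs to $\cA$. If $v$ is close enough to $w^n$, then $\mu(K^r V) \leq 2^{-n-1}$. Define
$$\theta = \frac{1}{r} \sum_{i = 0}^{r-1} \one_{K^i V}, \qquad w^{n+1} = \theta w^n + (1 - \theta) v, \qquad E_{n+1} = E_n \cap K^r V.$$
Since $|\theta(s x) - \theta(x)| \leq 1 / r$ for $s \in K$, we have
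$$\dv w^{n+1} \geq \theta \dv w^n + (1 - \theta) \dv v - C |K| / r.$$
As $\theta = 1$ on $V$, it follows that $f \leq \delta_{n+1} + \dv w^{n+1}$. Moreover $w^{n+1} = w^n$ off $E_n$, and $w^{n+1} = v$ off $E_{n+1}$. This completes the induction.

The flows $w^n$ converge almost everywhere to a flow $w^\infty$ with $f \leq \epsilon / 2 + \dv w^\infty$. Let $w$ be obtained by rounding $w^\infty$ down to multiples of $\epsilon / (2 |K|)$. Then $w$ is finite-valued and $f \leq \epsilon + \dv w$. It is simple off each $E_n$, so its level sets lie in $\overline{\cA}$.
\end{proof}

\begin{thm} \label{thm:model}
Let $\cA$ be a countable dense uniform algebra. Then there is a countable algebra $\cB$ with $\cA \subseteq \cB \subseteq \overline{\cA}$ whose Stone space is uniquely ergodic.
\end{thm}

\begin{proof}
Set $\cB_0 = \cA$. Obtain $\cB_{n+1} \subseteq \overline{\cA}$ from $\cB_n$ by adjoining the level sets of a flow given by Lemma \ref{lem:jordan}, for each $E \in \cB_n$ and each rational $\epsilon > 0$. Set $\cB = \bigcup_n \cB_n$. For $E \in \cB$, the inequality $\one_E \leq \mu(E) + \epsilon + \dv w$ is then an inequality between continuous functions on the Stone space. It holds everywhere, since the measure has full support. Integrating it against an invariant probability measure $\nu$ gives $\nu(E) \leq \mu(E) + \epsilon$. Thus $\nu \leq \mu$ on clopen sets, and so $\nu = \mu$.
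\end{proof}

\begin{proof}[Proof of Theorems \ref{intro:main} and \ref{intro:rel}]
Weak homogeneity over $\pi$ is necessary by Lemma \ref{lem:nec}. If it holds, apply Theorem \ref{thm:unif} and then Theorem \ref{thm:model}. The resulting algebra contains the preimages of the clopen subsets of $Y$, so $\pi$ is continuous on its Stone space. This proves Theorem \ref{intro:rel}. Taking $Y$ to be a point gives the equivalence of (i) and (ii) in Theorem \ref{intro:main}.

It remains to deduce (iii) from (ii) for free actions. If $G$ is amenable, then every minimal subset of our model carries an invariant measure. Since the unique invariant measure has full support, the model is minimal. If $G$ is non-amenable, then we apply Theorem \ref{thm:min} before applying Theorem \ref{thm:model}. Now $\overline{\cA}$ is syndetic, so $\cB$ is as well, and the model is minimal. In both cases $\mu$ has no atoms, so the Stone space is a Cantor set.
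\end{proof}

\section{Examples and counterexamples} \label{sec:ex}

We will use the following standard facts (see \cite{K10}). If an action has \emph{spectral gap}, meaning that $L^2(X, \mu) \ominus \mathbb{C}$ has no almost invariant vectors, then there are a window $K$ and $c > 0$ with
\begin{equation} \label{eqn:gap}
b_K(E) \geq c \, \mu(E) (1 - \mu(E)) \qquad \text{for all } E \subseteq X.
\end{equation}
Ergodic actions of groups with property (T) have spectral gap. For any action on $X$ and any Bernoulli shift $L^G$, the representation on $L^2(X \times L^G) \ominus L^2(X)$ embeds in a multiple of the regular representation. So it has no almost invariant vectors when $G$ is non-amenable.

We begin with the counterexample. Its construction is a surgery of the kind long used to produce actions without spectral gap (compare \cite{Sc81}).

\begin{proof}[Proof of Theorem \ref{intro:fail}]
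Let $\F_2 = \langle s_1, s_2 \rangle$ act on a non-atomic Bernoulli shift $(Z, \zeta)$. Let $X_0 = \N \times Z$, where the piece $\{n\} \times Z$ carries the measure $2^{-n} \zeta$. For $n \geq 2$ choose $Z_n \subseteq Z$ with $\zeta(Z_n) = 1 / n$. Since $\sum_{n \geq 2} 2^{-n} / n < 1 / 2$, there is a measure-preserving involution $\iota$ of $X_0$ which exchanges the sets $\{n\} \times Z_n$ with disjoint subsets of $\{1\} \times Z$ and fixes all other points. Let $s_2$ act on $X_0$ through the second coordinate. Let $s_1$ act by $\iota$ followed by its action on the second coordinate.

This action of $\F_2$ is weakly mixing. Indeed, $s_2$ is mixing on each piece, so a finite-dimensional invariant subspace of $L^2(X_0)$ consists of functions which are constant on each piece. If $f$ and $f \circ s_1$ are both of this form, then the value of $f$ on the $n^\text{th}$ piece equals its value on the first.

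Let $G$ act on $X_0$ and on $Z$ through $\F_2$. Set $X = X_0 \times \{0, 1\}^G$ and $X' = Z \times \{0, 1\}^G$, using the uniform Bernoulli measure on $\{0, 1\}^G$, and write $\mu$ and $\mu'$ for the product measures. The action on $X$ is free and weakly mixing. The action on $X'$ has spectral gap, so it satisfies (\ref{eqn:gap}) for some $K$ and $c$. Identify $B_n = \{n\} \times Z \times \{0, 1\}^G$ with $X'$. For each fixed $g \in G$, the two actions of $g$ agree on $B_n$ outside a set of relative measure $O(1 / n)$. In particular, the sets $B_n$ become arbitrarily invariant. So we can fix $E = B_m$ with $b_K(E) < c \, \mu(E) (1 - \mu(E))$.

Suppose that $G \acts (X, \mu)$ is weakly homogeneous. Then there are maps $\psi_n : X \rightarrow \{0, 1\}$ with $\dist_{\mu_{B_n}}(\psi_n^K) \rightarrow \dist_\mu(\one_E^K)$. View $E_n = \{x \in B_n : \psi_n(x) = 1\}$ as a subset of $X'$. Then $\mu'(E_n) \rightarrow \mu(E)$, and $b_K(E_n)$, computed in $X'$, converges to $b_K(E)$. This contradicts (\ref{eqn:gap}). Now apply Lemma \ref{lem:nec}.
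\end{proof}

For the positive results we use the following relative form of the theorem of Ab\'{e}rt and Weiss \cite{AW13}, which says that Bernoulli shifts are weakly contained in every free action (see also \cite{TD15}). It is the case of \cite[Lemma 5.1]{S16} where the given joining is the diagonal one.

\begin{lem}[Seward] \label{lem:seward}
Let $G \acts (X, \mu)$ and $G \acts (Z, \zeta)$ be free, and suppose that the latter is weakly contained in every free {\pmp} action of $G$. Let $\alpha$ and $\gamma$ be finite-valued maps on $X$ and on $X \times Z$, respectively. Then for every window $F$ and $\epsilon > 0$ there is a map $\psi$ on $X$ with
$$|\dist_\mu(\alpha, \psi^F) - \dist_{\mu \times \zeta}(\alpha, \gamma^F)| < \epsilon.$$
\end{lem}

The hypothesis of Theorem \ref{intro:pos}.(iii) means the following. For all finite-valued maps $\alpha$ and $\phi$ on $X$, all $F$, and all $\epsilon > 0$, there is $\psi$ on $X$ with
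\begin{equation} \label{eqn:absorb}
|\dist_\mu(\alpha, \psi^F) - \dist_\mu(\alpha) \times \dist_\mu(\phi^F)| < \epsilon.
\end{equation}

\begin{proof}[Proof of Theorem \ref{intro:pos}]
By Theorem \ref{intro:main} it suffices to check weak homogeneity. In case (i), inequality (\ref{eqn:gap}) shows that a $(K, \delta)$-invariant set has measure at least $1 - \delta / c$, so we may take $\psi = \phi$. In case (iii), apply (\ref{eqn:absorb}) with $\alpha = \one_B$ and with $\epsilon \mu(B)$ in place of $\epsilon$. This gives the required $\psi$ for every non-null set $B$. An infinite power satisfies (\ref{eqn:absorb}), because we can approximate $\alpha$ by a function of finitely many factors and move $\phi$ to the remaining factors. Finally, case (ii) reduces to case (iii) by Lemma \ref{lem:seward} with $Z = X$.
\end{proof}

Every free ergodic action of an amenable group is weakly contained in a Bernoulli shift \cite{K12}, so case (ii) recovers the amenable Jewett--Krieger theorem.

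\begin{proof}[Proof of Corollary \ref{intro:generic}]
We use the weak topology on the space of actions on a non-atomic standard probability space. It is enough to test (\ref{eqn:absorb}) on countably many choices of $\alpha$, $\phi$, $F$, and $\epsilon$, and each choice defines an open set of actions. So the actions satisfying (\ref{eqn:absorb}) form a $G_\delta$ set. This set is dense, since every action is a factor of its infinite power and hence a limit of conjugates of that power \cite[Section 10]{K10}. A generic action is free \cite[Section 10]{K10}, and it is weakly mixing when $G$ does not have property (T) \cite{KP08}. Now apply Theorem \ref{intro:pos}.(iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:bern}]
Both actions are free and ergodic. If $G$ is amenable then both have strictly ergodic models, so assume that $G$ is non-amenable. We show that one action is weakly homogeneous if and only if the other is.

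Suppose that the product is weakly homogeneous, and fix $\phi$ on $X$, a window $F$, and $\epsilon > 0$. If $B \subseteq X$ is sufficiently invariant, then so is $B \times L^G$. Hence there is $\gamma$ on $X \times L^G$ such that the law of $\gamma^F$ on $B \times L^G$ is within $\epsilon / 2$ of $\dist_\mu(\phi^F)$. Lemma \ref{lem:seward}, with $\alpha = \one_B$ and error $\epsilon \mu(B) / 2$, replaces $\gamma$ by a suitable map on $X$.

Conversely, suppose that $X$ is weakly homogeneous, and fix $\phi$ on $X \times L^G$, a window $F$, and $\epsilon > 0$. By Lemma \ref{lem:seward} we may assume that $\phi$ depends only on the $X$-coordinate. Since $L^2(X \times L^G) \ominus L^2(X)$ has no almost invariant vectors, there are $K$ and $C$ such that $\|\one_B - f_B\|_2^2 \leq C b_K(B)$ for all $B \subseteq X \times L^G$. Here $f_B$ is the conditional expectation of $\one_B$ on $X$. So for $B_0 = \{f_B > 1 / 2\} \subseteq X$, the set $B \triangle (B_0 \times L^G)$ has measure at most $4 C b_K(B)$. If $B$ is sufficiently invariant, then so is $B_0$, and the normalized measures on $B$ and on $B_0 \times L^G$ are close in total variation. A map $\psi$ which works for $B_0$ with error $\epsilon / 2$ therefore works for $B$ with error $\epsilon$.
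\end{proof}

\begin{thebibliography}{99}

\bibitem{AW13}
M. Ab\'{e}rt and B. Weiss,
\textit{Bernoulli actions are weakly contained in any free action}, Ergodic Theory Dynam. Systems 33 (2013), 323--333.

\bibitem{E74}
I. Ekeland,
\textit{On the variational principle}, J. Math. Anal. Appl. 47 (1974), 324--353.

\bibitem{FT17}
J. Frisch and O. Tamuz,
\textit{Symbolic dynamics on amenable groups: the entropy of generic shifts}, Ergodic Theory Dynam. Systems 37 (2017), 1187--1210.

\bibitem{GTWZ}
E. Glasner, T. Tsankov, B. Weiss, and A. Zucker,
\textit{Bernoulli disjointness}, Duke Math. J. 170 (2021), 615--651.

\bibitem{HR73}
G. Hansel and J.-P. Raoult,
\textit{Ergodicity, uniformity and unique ergodicity}, Indiana Univ. Math. J. 23 (1973), 221--237.

\bibitem{J70}
R. I. Jewett,
\textit{The prevalence of uniquely ergodic systems}, J. Math. Mech. 19 (1970), 717--729.

\bibitem{K10}
A. Kechris,
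Global Aspects of Ergodic Group Actions. Mathematical Surveys and Monographs 160, Amer. Math. Soc., 2010.

\bibitem{K12}
A. Kechris,
\textit{Weak containment in the space of actions of a free group}, Israel J. Math. 189 (2012), 461--507.

\bibitem{KP08}
D. Kerr and M. Pichot,
\textit{Asymptotic Abelianness, weak mixing, and property T}, J. Reine Angew. Math. 623 (2008), 213--235.

\bibitem{Ke59}
H. Kesten,
\textit{Full Banach mean values on countable groups}, Math. Scand. 7 (1959), 146--156.

\bibitem{Kr72}
W. Krieger,
\textit{On unique ergodicity}, Proceedings of the Sixth Berkeley Symposium on Mathematical Statistics and Probability, Vol. II, Univ. California Press, 1972, 327--346.

\bibitem{L21}
L. Lov\'{a}sz,
\textit{Flows on measurable spaces}, Geom. Funct. Anal. 31 (2021), 402--437.

\bibitem{Ro81}
J. Rosenblatt,
\textit{Uniqueness of invariant means for measure-preserving transformations}, Trans. Amer. Math. Soc. 265 (1981), 623--636.

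\bibitem{Ros}
A. Rosenthal,
\textit{Strictly ergodic models and amenable group actions}, unpublished manuscript.

\bibitem{Sc81}
K. Schmidt,
\textit{Amenability, Kazhdan's property T, strong ergodicity and invariant means for ergodic group-actions}, Ergodic Theory Dynam. Systems 1 (1981), 223--236.

\bibitem{S16}
B. Seward,
\textit{Weak containment and Rokhlin entropy}, arXiv preprint, 2016.

\bibitem{TD15}
R. Tucker-Drob,
\textit{Weak equivalence and non-classifiability of measure preserving actions}, Ergodic Theory Dynam. Systems 35 (2015), 293--336.

\bibitem{W85}
B. Weiss,
\textit{Strictly ergodic models for dynamical systems}, Bull. Amer. Math. Soc. 13 (1985), 143--146.

\bibitem{W12}
B. Weiss,
\textit{Minimal models for free actions}, Dynamical systems and group actions, Contemp. Math. 567, Amer. Math. Soc., 2012, 249--264.

\end{thebibliography}

\end{document}
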